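\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\d{\mathrm{d}}
\def\e{\mathrm{e}}
\def\i{\mathrm{i}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title[Continued fractions, diffusions and beta ensembles]{Continued fractions for diffusion processes and for the limits of beta ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Comtet and Tourigny expanded the Riccati variable of a diffusion in an asymptotic continued fraction. We show that their moment condition does not imply convergence: for a class of regular drifts, the fraction converges exactly when the drift is not square integrable. We then extend their theorem on Brownian environments to exponential variances and to planar environments, and find the joint law of all the coefficients. This yields, for every $\beta>0$, explicit semi-infinite tridiagonal matrices whose spectra give exactly the hard-edge and $\mathrm{Sine}_\beta$ processes.
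\end{abstract}

\maketitle

\section{Introduction}

Comtet \& Tourigny \cite{CT} found that the excursions of a linear diffusion can often be described by a continued fraction
\begin{equation}\label{fraction}
u_0(x)+\cfrac{2\lambda/a(x)}{u_1(x)+\cfrac{2\lambda/a(x)}{u_2(x)+\cdots}}\,.
\end{equation}
To explain how, let $a>0$ and $W$ be continuous functions on $\R$. Let $X$ be the diffusion with generator
$$
\mathscr G_W=\frac a2\,\e^{-2W}\frac{\d}{\d x}\Big[\e^{2W}\frac{\d}{\d x}\Big],
$$
reflected at $-\infty$ if that boundary is non-singular. Write $H(x)$ for the hitting time of $x$. For $\lambda>0$ and $y\le x$ we have $\E_y\,\e^{-\lambda H(x)}=\phi(y)/\phi(x)$, where $\phi$ is an increasing solution of $\mathscr G_W\phi=\lambda\phi$. The \emph{Riccati variable} $U=\phi'/\phi$, called $U_-$ in \cite{CT}, satisfies
\begin{equation}\label{riccati}
U'+U^2+2W'U=2\lambda/a,
\end{equation}
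and (\ref{fraction}) is its expansion about $\lambda=0$. We treat only this variable, which describes the excursions below $x$; the excursions above $x$ are handled by reflection.

We address two questions. For which diffusions does (\ref{fraction}) converge? And for which other random environments can the joint law of the coefficients be found? The second question leads to random matrix theory.

\subsection{The moment condition}\label{momentSection}
Let $\nu(x,\cdot)$ be the L\'evy measure of the durations of the finite excursions below $x$, so that
$$
U(x,\lambda)=u_0(x)+2\int_{(0,\infty)}(1-\e^{-\lambda t})\,\nu(x,\d t),\qquad u_0(x)=U(x,0+).
$$
The moment condition of \cite{CT} reads
\begin{equation}\tag{M}
s_n:=\frac1{(n+1)!}\int_{(0,\infty)}t^{n+1}\,\nu(x,\d t)<\infty\quad\text{for every }n\ge0.
\end{equation}
By Theorem 1 of \cite{CT}, it implies that there are positive $u_1(x),u_2(x),\dots$ such that (\ref{fraction}), truncated at $u_n$, equals $U(x,\lambda)+O(\lambda^{n+1})$ as $\lambda\to0+$. (The non-degeneracy assumed there is automatic here, because the speed measure has a positive density.) Conversely, (M) holds if $U$ equals such a fraction with positive coefficients whose sum diverges.

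We shall use two classical facts \cite{Ak,LW}. First, a fraction (\ref{fraction}) with positive coefficients converges for every $\lambda>0$ if $\sum u_n(x)=\infty$, and diverges for every $\lambda\ne0$ otherwise. Second, under (M), the series $\sum u_n(x)$ diverges if and only if the Stieltjes moment problem for $(s_n)$ is determinate, and Carleman's condition $\sum s_n^{-1/(2n)}=\infty$ suffices for this. These criteria, like their reformulations in terms of discrete strings \cite{EK,To}, involve the coefficients or the moments. We want a criterion in terms of the drift.

\subsection{Brownian environments and random matrices}
When $a\equiv1$ and $W$ is a Brownian motion with positive drift, Theorem 3 of \cite{CT} gives a stationary solution of the equations for the $u_n$ in which they are independent, with a common gamma law. Related independence results come from iterating Pitman-type transforms \cite{OY,KO}. In particular, Chhaibi \cite{Ch} obtains finitely many independent gamma variables for each finite root system. Bougerol \& Defosseux \cite{BD} obtain infinitely many independent exponential variables in the affine case, which is a zero-temperature relative of Theorem \ref{gammaTheorem} below.

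The finite Hermite and Laguerre beta ensembles have tridiagonal models \cite{DE}, whereas their local limits are described by random differential operators. Ram\'{\i}rez \& Rider \cite{RR} identified the hard-edge limit $\Lambda_0<\Lambda_1<\cdots$, with parameters $\beta>0$ and $\alpha>-1$, as the spectrum of a diffusion in a Brownian environment. The bulk limit $\mathrm{Sine}_\beta$ is the spectrum of a Dirac operator driven by two Brownian motions \cite{VV1}. It is also the zero set of the stochastic zeta function $\zeta_\beta$ of Valk\'o \& Vir\'ag \cite{VV2}; see \cite{LV} for the Hua--Pickrell extension. The Taylor coefficients of $\zeta_\beta$ are given in \cite{VV2} by iterated Brownian integrals. There, the first of these integrals is shown to be inverse gamma (its reciprocal is a multiple of $v_1$ below), and their joint law is described by a partial differential equation.

\subsection{Main results and plan of the paper}
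Throughout, Brownian motions are two-sided with unit variance, and environments matter only through their increments. In \S\ref{algorithmSection} we fix the constants of integration in the expansion algorithm of \cite{CT}. This is used in \S\ref{convergenceSection} to sharpen Theorem 1 of \cite{CT} as follows.

\begin{theorem}\label{convergenceTheorem}
Let $a\equiv1$, let the drift $b=W'$ be locally bounded, and let $x\in\R$.
\begin{enumerate}[(i)]
\item If {\rm(M)} holds, then
$$
\sum_{n=0}^\infty u_n(x)\le\int_{-\infty}^x b(y)^2\,\d y.
$$
Hence (\ref{fraction}) diverges for every $\lambda\neq0$ when this integral is finite.
\item Let $q>0$ be non-increasing on $[1,\infty)$, with $t^\gamma q(t)$ non-decreasing for some $\gamma\in(0,1)$. If $b(-t)\ge q(t)$ for all large $t$, then {\rm(M)} holds. If also $\int_1^\infty q^2=\infty$, then (\ref{fraction}) converges to $U(x,\lambda)$ for every $\lambda>0$.
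\end{enumerate}
In particular, if $b(-t)/q(t)$ stays between two positive constants for large $t$, then {\rm(M)} holds, and the fraction converges if and only if $\int_{-\infty}^xb^2=\infty$.
\end{theorem}

For example, let $b(y)=|y|^{-p}$ near $-\infty$, with $0\le p<1$. Then (M) always holds, but the fraction converges only for $p\le1/2$. For irregular drifts we claim only the necessity given by (i).

In \S\ref{gammaSection} we turn to Brownian environments. We write $\chi^2_k$ for the gamma law with density proportional to $y^{k/2-1}\e^{-y/2}$.

\begin{theorem}\label{gammaTheorem}
Let $a(x)=\e^{-2cx}$ with $c\ge0$, let $W$ be a Brownian motion with drift $\mu>-c$, and fix $x$. Almost surely, $u_0(x)=0$, {\rm(M)} holds, and (\ref{fraction}) converges to $U(x,\lambda)$ for every $\lambda>0$. The coefficients are independent, with
$$
u_n(x)\sim\chi^2_{2\mu+2nc}\,,\qquad n\ge1,
$$
and they determine $W(y)-W(x)$ for all $y\le x$.
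\end{theorem}

The case $c=0$ contains Theorem 3 of \cite{CT}. In \S\ref{planarSection} we add a second noise and consider the Stratonovich equation
\begin{equation}\label{planar}
\d M=-z\e^{cx}(1+M^2)\,\d x+2M\circ\d W+2\,\d Z.
\end{equation}
If $Z$ were absent, $U=-z\e^{cx}/M$ would solve (\ref{riccati}) with $2\lambda=-z^2$, $a=\e^{-2cx}$ and the environment $W-cx/2$. For $\theta>0$ and $\eta\in\R$, let $\mathrm P(\theta,\eta)$ be the Pearson law with density proportional to
$$
(1+r^2)^{-(\theta+1)/2}\,\e^{\eta\arctan r},\qquad r\in\R.
$$
Thus $\mathrm P(\theta,0)$ is the law of a standard Gaussian variable divided by an independent $\chi_\theta$ variable, and $\mathrm P(1,0)$ is the Cauchy law.

\begin{theorem}\label{planarTheorem}
Let $c\ge0$, and let $W,Z$ be independent Brownian motions with drifts $\mu>-c/2$ and $\eta\in\R$. There are jointly stationary adapted processes $v_n,r_n$, $n\ge1$, with the following properties.
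\begin{enumerate}[(i)]
\item For each $x$, the variables $v_1(x),r_1(x),v_2(x),r_2(x),\dots$ are independent, and
$$
v_n(x)\sim\chi^2_{2\mu+(2n-1)c}\,,\qquad r_n(x)\sim\mathrm P(\mu+nc,\eta).
$$
\item For each $x$ and each non-real $z$, with $\omega=\e^{-cx}/z$, the fraction
\begin{equation}\label{jfraction}
M(x,z)=v_1\omega+r_1-\cfrac{1+r_1^2}{v_2\omega+r_1+r_2-\cfrac{1+r_2^2}{v_3\omega+r_2+r_3-\cdots}}
\end{equation}
converges almost surely. A continuous version of $M(\cdot,z)$ solves (\ref{planar}).
\end{enumerate}
\end{theorem}

Given positive $v_1,v_2,\dots$ and real $r_0,r_1,\dots$, let $J(v,r)$ be the symmetric tridiagonal matrix with entries
\begin{equation}\label{jacobi}
J_{n,n}=\frac{r_{n-1}+r_n}{v_n}\,,\qquad J_{n,n+1}=\sqrt{\frac{1+r_n^2}{v_nv_{n+1}}}\,,\qquad n\ge1.
\end{equation}
A superscript $(n)$ denotes the top left $n\times n$ corner of a matrix. In \S\ref{matrixSection} we deduce the following.

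\begin{theorem}\label{matrixTheorem}
Let $\beta>0$. The two matrices below are almost surely Hilbert--Schmidt.
\begin{enumerate}[(i)]
\item Let $\alpha>-1$ and let $u_n\sim\chi^2_{\beta(\alpha+n)}$, $n\ge1$, be independent. The set of non-zero eigenvalues of $\beta J(u,0)$ has the law of $\{\pm\Lambda_k^{-1/2}:k\ge0\}$.
\item Let $v_n\sim\chi^2_{(2n-1)\beta+2}$, $n\ge1$, and $r_n\sim\mathrm P(n\beta+1,0)$, $n\ge0$, be independent, and set $S=\frac\beta2J(v,r)$. The reciprocals of the non-zero eigenvalues of $S$ form a $\mathrm{Sine}_\beta$ process of intensity $1/(2\pi)$. Almost surely, $\det(I-\lambda S^{(n)})$ converges locally uniformly in $\lambda\in\C$, and the limit has the law of $\zeta_\beta$.
\end{enumerate}
\end{theorem}

No scaling limit is involved in these spectral identities. We know of no earlier tridiagonal models of this kind for the limiting processes.

\section{The expansion algorithm on the whole line}\label{algorithmSection}

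The algorithm of \cite{CT} alternates an $h$-transform with Krein duality. Here we identify the solution that it selects at each step. When $W$ is merely continuous, (\ref{riccati}) means that $Y=\e^{2W}U$ satisfies
\begin{equation}\label{Yequation}
Y'=2\lambda\,\e^{2W}/a-\e^{-2W}Y^2.
\end{equation}
For Brownian $W$ this agrees with the Stratonovich interpretation. Set
$$
u[W](x)=\frac{\e^{-2W(x)}}{\int_{-\infty}^x\e^{-2W}}\,,\qquad W^h=W+\int_0^xu[W],\qquad W^*=\tfrac12\ln a-W,
$$
with $u[W]=0$ if the integral in the denominator diverges. The function $u[W]$ solves (\ref{riccati}) for $\lambda=0$. Substitution in (\ref{Yequation}) shows that, if $U$ is a positive solution in the environment $W$, then $U-u[W]$ is a solution in $W^h$ and $2\lambda/(aU)$ is a solution in $W^*$.

Let $\lambda>0$. The solution started from $0$ at a point $l$ is positive and finite on $(l,\infty)$. By duality, so is the solution started from $+\infty$ at $l$. As $l\downarrow-\infty$, the first increases and the second decreases, and every positive solution on $\R$ lies between them. Their limits $U^{\min}[W]$ and $U^{\max}[W]$ are therefore the smallest and the largest positive solutions on $\R$.

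\begin{proposition}\label{stepProposition}
For $\lambda>0$,
$$
U^{\min}[W]=\frac{2\lambda/a}{U^{\max}[W^*]}\,,\qquad U^{\max}[W]=u[W]+U^{\min}[W^h].
$$
Moreover $U^{\max}[W]\downarrow u[W]$ as $\lambda\downarrow0$. The positive solution is unique if $\e^{-2W}$ or $\e^{2W}/a$ fails to be integrable at $-\infty$.
\end{proposition}

\begin{proof}
The first identity holds because $U\mapsto2\lambda/(aU)$ is an order-reversing bijection between positive solutions.

Let $U<\tilde U$ be non-negative solutions on $\R$ for the same $\lambda\ge0$, and put $D=\e^{2W}(\tilde U-U)$. By (\ref{Yequation}), $D'\le-\e^{-2W}D^2$, that is, $(1/D)'\ge\e^{-2W}$. Integration gives
\begin{equation}\label{gap}
\tilde U-U\le u[W].
\end{equation}
This proves uniqueness when $\e^{-2W}$ is not integrable, and the other case follows by duality.

The solution started from $+\infty$ at $l$ satisfies $(1/Y)'\le\e^{-2W}$, whence $U^{\max}[W]\ge u[W]$. The difference is a non-negative solution in $W^h$. It is positive, because $Y'>0$ at any zero of a solution of (\ref{Yequation}). The function $\e^{-2W^h}$ is never integrable at $-\infty$. This is clear if $u[W]=0$; otherwise it is a multiple of $h'/h^2$, with $h=\int_{-\infty}^x\e^{-2W}$. Uniqueness now gives the second identity.

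Finally, by comparison, $U^{\max}[W]$ decreases as $\lambda\downarrow0$ to a solution for $\lambda=0$ which is at least $u[W]$. By (\ref{gap}) with $U=0$, it is at most $u[W]$.
\end{proof}

The Riccati variable of $X$ is $U^{\min}[W]$: either the positive solution is unique, or $-\infty$ is non-singular and reflection selects the smallest one. Starting from any environment $W_k$, define for $n\ge k$
\begin{equation}\label{recursion}
u_n=u[W_n],\qquad W_{n+1}=\tfrac12\ln a-W_n-\int_0^xu_n,\qquad U_n=U^{\max}[W_n].
\end{equation}
Proposition \ref{stepProposition} gives
\begin{equation}\label{remainder}
U_n=u_n+\frac{2\lambda/a}{U_{n+1}}\,,\qquad u_n=\lim_{\lambda\to0+}U_n.
\end{equation}

We need one more formula. Suppose that the speed measure $m(\d y)=2\e^{2W}a^{-1}\d y$ is finite near $-\infty$, and normalise $\phi$ by $\phi(x)=1$. Since $\phi$ is the limit of the solutions with $\phi'(l)=0$, dominated convergence gives, on $(-\infty,x]$,
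\begin{equation}\label{green}
\e^{2W(y)}\phi'(y)=\lambda\int_{-\infty}^y\phi\,\d m,\qquad \phi=1-\lambda K\phi.
\end{equation}
Here
$$
Kf(y)=\int_y^x\e^{-2W(s)}\int_{-\infty}^sf\,\d m\,\d s
$$
is the Green operator of $X$ killed at $x$.

\section{Proof of Theorem \ref{convergenceTheorem}}\label{convergenceSection}

\subsection{Divergence}
The argument is a step-by-step sum rule, in the spirit of \cite{KS}. Square integrability plays a similar part in the Szeg\H{o} theorem for strings \cite{BeD}.

As $a\equiv1$, the functions $\e^{\pm2W}$ cannot both be integrable at $-\infty$, so $U=U^{\max}[W]$. Apply (\ref{recursion}) with $W_0=W$. Under (M), the coefficients of the asymptotic expansion of $U$ obey the recursion (\ref{remainder}), which determines them. They are therefore the $u_n$ of (\ref{recursion}). With $b_n=W_n'$ we have $b_{n+1}=-b_n-u_n$, and so
\begin{equation}\label{sumrule}
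u_n'=-u_n^2-2b_nu_n=b_n^2-b_{n+1}^2.
\end{equation}

Suppose that $b_n\in L^2(-\infty,x)$. We claim that $\liminf_{y\to-\infty}u_n(y)=0$. Otherwise $u_n\ge\varepsilon>0$ near $-\infty$, and there
$$
(1/u_n)'=1+2b_n/u_n\ge\tfrac12-2b_n^2/\varepsilon^2.
$$
This forces $1/u_n(y)\to-\infty$ as $y\to-\infty$, which is absurd.

Integrate (\ref{sumrule}) from $l$ to $x$, and let $l\to-\infty$ along a sequence on which $u_n(l)\to0$. We find that $b_{n+1}\in L^2(-\infty,x)$ and
$$
u_n(x)=\int_{-\infty}^xb_n^2-\int_{-\infty}^xb_{n+1}^2.
$$
Induction and summation over $n$ prove (i).

\subsection{Convergence}
Under the hypothesis of (ii), $\e^{2W}$ is integrable at $-\infty$ and $\e^{-2W}$ is not, so $H(x)$ is almost surely finite from every $y<x$. By (\ref{green}),
$$
U(x,\lambda)=2\lambda\int_{-\infty}^x\e^{2W(y)-2W(x)}\,\E_y\,\e^{-\lambda H(x)}\,\d y.
$$
Hence $u_0=0$. Differentiating $U/(2\lambda)$ at $\lambda=0+$, and using Kac's moment formula $\E_yH(x)^n=n!\,K^n1(y)$, we obtain
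\begin{equation}\label{moments}
s_n=\int_{-\infty}^x\e^{2W(y)-2W(x)}K^n1(y)\,\d y\in(0,\infty].
\end{equation}

Extend $q$ by the constant $q(1)$ on $(-\infty,1]$, and put $Q(t)=\int_0^tq$ and $\kappa=2\gamma/(1-\gamma)$. Since $q$ is non-increasing and $t^\gamma q(t)$ is non-decreasing on $(0,\infty)$, the function $q$ is locally Lipschitz, $Q(\infty)=\infty$, and $Q(t)\le tq(t)/(1-\gamma)$ for $t>0$. Thus, for almost every $t>0$,
$$
0\le-\frac{q'}q\le\frac\gamma t\le\frac{\kappa q}{2Q}\,.
$$
Fix $n$, define $t_n$ by $Q(t_n)=(2n+1)\kappa$, and let $h(t)=1/q(\max\{t,t_n\})$. Then $h$ is non-decreasing and $hq\ge1$. By the last display, $h^j\e^{-Q/2}$ is non-increasing for $0\le j\le2n+1$. Therefore, for $0\le j\le2n$,
\begin{equation}\label{tail}
\int_s^\infty h^j\e^{-Q}\le\int_s^\infty\big(h^{j+1}\e^{-Q/2}\big)\,q\,\e^{-Q/2}\le2h^{j+1}(s)\,\e^{-Q(s)}.
\end{equation}

We now regard functions of $y\le x$ as functions of $t=-y\ge-x$. The hypothesis on $b$ gives a constant $C$, independent of $n$, such that
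$$
\e^{2W(-t)-2W(-s)}\le C\e^{2Q(s)-2Q(t)}\qquad\text{for }-x\le s\le t.
$$
Using (\ref{tail}), and then $hq\geq1$ and the monotonicity of $h$, we get
$$
K(h^j\e^Q)(t)\le4C\int_{-x}^th^{j+1}\e^Q\le4C\,h^{j+2}(t)\,\e^{Q(t)},\qquad 0\le j\le2n.
$$
Since $1\le\e^{Q-Q(-x)}$, it follows that $K^n1\le(4C)^nh^{2n}\e^{Q-Q(-x)}$. By (\ref{moments}) and (\ref{tail}),
$$
s_n\le2C(4C)^nh(-x)^{2n+1}.
$$
This proves (M).

For large $n$ we have $h(-x)=1/q(t_n)$, so $s_n^{-1/(2n)}\ge C'q(t_n)^{1+1/(2n)}$ for some $C'>0$. Now
$$
q(t_n)^{1+1/(2n)}\ge\tfrac12q(t_n)-4^{-n}\qquad\text{and}\qquad 2\kappa\,q(t_n)\ge\int_{t_n}^{t_{n+1}}q^2.
$$
So Carleman's condition holds if $\int_1^\infty q^2=\infty$, and the fraction then converges. Its limit is $U$, because the positivity of the remainders in (\ref{remainder}) places $U$ between consecutive truncations. This proves (ii). The last assertion follows on replacing $q$ by a constant multiple. \qed

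\section{A Brownian environment with exponential variance}\label{gammaSection}

\subsection{The output theorem}
In place of the Fokker--Planck equation of \cite{CT} we use the following result. The law is due to Dufresne \cite{Du}, and the rest to Matsumoto \& Yor \cite{MY} and O'Connell \& Yor \cite{OY}. We recall the proof by reversibility, because it is the model for Proposition \ref{planarOutput}.

\begin{proposition}\label{output}
Let $G$ be a Brownian motion with drift $\theta>0$, and set
$$
u(x)=\frac{\e^{2G(x)}}{\int_{-\infty}^x\e^{2G}}\,,\qquad \widehat G(x)=-G(x)+\int_0^xu.
$$
Then $\widehat G$ is a Brownian motion with drift $\theta$. For each $x$, $u(x)$ has the law $\chi^2_{2\theta}$ and is independent of the increments of $\widehat G$ on $(-\infty,x]$.
\end{proposition}

\begin{proof}
The process $\xi=\ln u$ is stationary and solves $\d\xi=2\,\d G-\e^\xi\d x$. It is thus a reversible diffusion, with invariant density proportional to $\exp(\theta\xi-\e^\xi/2)$. For $l<x$ and $0\le t\le x-l$,
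\begin{align*}
2[G(l+t)-G(l)]&=\xi(l+t)-\xi(l)+\textstyle\int_0^t\e^{\xi(l+s)}\,\d s,\\
2[\widehat G(x)-\widehat G(x-t)]&=\xi(x-t)-\xi(x)+\textstyle\int_0^t\e^{\xi(x-s)}\,\d s.
\end{align*}
So $(\xi(x),\widehat G(x)-\widehat G(x-\cdot))$ has the law of $(\xi(l),G(l+\cdot)-G(l))$. The two components of the latter are independent, and $l$ and $x$ are arbitrary.
\end{proof}

\subsection{Proof of Theorem \ref{gammaTheorem}}
Apply (\ref{recursion}) with $W_1=W^*$, so that $U=2\lambda/(aU_1)$. For $G_n=-W_n$, the recursion reads
$$
G_1=W+cx,\qquad u_n=\frac{\e^{2G_n}}{\int_{-\infty}^x\e^{2G_n}}\,,\qquad G_{n+1}=\widehat G_n+cx.
$$
By Proposition \ref{output} and induction, $G_n$ is a Brownian motion with drift $\mu+nc>0$, and $u_n(x)\sim\chi^2_{2\mu+2nc}$. The variables $u_{n+1}(x),u_{n+2}(x),\dots$ are functions of the increments of $\widehat G_n$ on $(-\infty,x]$, so they are jointly independent of $u_n(x)$. As this holds for every $n$, the whole sequence is independent.

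In particular $\sum u_n(x)=\infty$ almost surely. The fraction therefore converges, and its limit is $U$ by (\ref{remainder}). Also $u_0=0$, because $U_1\to u_1>0$ as $\lambda\to0+$. Condition (M) follows from the converse statement recalled in \S\ref{momentSection}.

For the last assertion, normalise $W(x)=0$. Then $1/U(x,\cdot)$ is the characteristic function of the string $\mathbf m$ given by
$$
\mathbf m(\mathbf x)=\int_y^x2\e^{2W}/a\qquad\text{at}\qquad\mathbf x=\int_y^x\e^{-2W}.
$$
By Krein's uniqueness theorem \cite{KW}, it determines $\mathbf m$. The relation $\int_0^{\mathbf x}\sqrt{\mathbf m'}=\int_y^x\sqrt{2/a}$ then gives $y$ in terms of $\mathbf x$, and $\mathbf m'=2\e^{4W}/a$ gives $W(y)$. \qed

\begin{remark}
Every positive solution on $\R$ of the homogeneous equation in $W_n$ has the form $\e^{2G_n}/(C+\int_{-\infty}^x\e^{2G_n})$ with $C\ge0$. It tends to $0$ at $-\infty$ unless $C=0$. So the system for $u_1,u_2,\dots$ has only one positive stationary solution. Uniqueness was left as an assumption in the closing discussion of \cite{CT}.
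\end{remark}

\section{A planar Brownian environment}\label{planarSection}

Each step of the expansion now has two halves. We subtract the pole of $M$ at $z=0$, and then apply a rotation of the half-plane that creates a new pole there. Proposition \ref{output} governs the first half, and we need a counterpart for the second. Rotations of this kind, and the removal of a spectral point, also occur in the study of Palm measures in \cite{VV3}.

\subsection{A planar output theorem}
In the next result the law of $r$ is known \cite{BCFY}, and the substitution $r=\sinh\xi$ comes from the proof of Bougerol's identity in \cite{ADY}. The point is the assertion about the output $(\widehat V,\widehat Z)$.

\begin{proposition}\label{planarOutput}
Let $V,Z$ be independent Brownian motions with drifts $\theta>0$ and $\eta\in\R$. Set
$$
r(x)=2\int_{-\infty}^x\e^{2V(y)-2V(x)}\,\d Z(y),\quad
\widehat V=V+\tfrac12\ln(1+r^2),\quad \widehat Z=Z-\arctan r.
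$$
Then the increments of $(\widehat V,\widehat Z)$ have the same law as those of $(V,Z)$. For each $x$, $r(x)$ has the law $\mathrm P(\theta,\eta)$ and is independent of the increments of $(\widehat V,\widehat Z)$ on $(-\infty,x]$.
\end{proposition}

\begin{proof}
The integral converges because $\theta>0$. The process $r$ is stationary, and
\begin{equation}\label{requation}
\d r=-2r\circ\d V+2\,\d Z=-2r\,\d V+2\,\d Z+2r\,\d x.
\end{equation}
Write $r=\sinh\xi=\tan\varphi$ with $|\varphi|<\pi/2$, and put $\Omega=V+\i Z$. Since $\d\langle r\rangle=4(1+r^2)\,\d x$, It\^o's formula gives
$$
\d\xi=2(\cos\varphi\,\d Z-\sin\varphi\,\d V)=2\Im(\e^{-\i\varphi}\d\Omega).
$$
Fix $l<x$. By L\'evy's characterisation,
$$
\e^{-\i\varphi}\d\Omega=\d\Gamma_1+\i\,\d\Gamma_2+\e^{-\i\varphi}(\theta+\i\eta)\,\d x
$$
defines independent driftless Brownian motions $\Gamma_1,\Gamma_2$ on $[l,x]$, independent of $\xi(l)$. Then
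$$
\d\xi=2\,\d\Gamma_2+2\Big(\frac\eta{\cosh\xi}-\theta\tanh\xi\Big)\d x.
$$
Thus $\xi$ is a stationary one-dimensional diffusion, and so is reversible. Its invariant density is proportional to $(\cosh\xi)^{-\theta}\e^{\eta\varphi}$, which gives the law of $r$. Since the drift is Lipschitz, $\xi$ is a function of $\xi(l)$ and $\Gamma_2$, and is independent of $\Gamma_1$.

Let $F(\xi)=\ln(1-\i\sinh\xi)$, so that $\widehat\Omega:=\widehat V+\i\widehat Z=\Omega+F(\xi)$ and $F'(\xi)=-\i\e^{\i\varphi}$. Consider the midpoint $\Theta=\Omega+\frac12F(\xi)$. In its It\^o differential the terms in $\d\Gamma_2$ cancel, leaving
$$
\d\Theta=\e^{\i\varphi}\,\d\Gamma_1+g(\xi)\,\d x
$$
for a bounded function $g$. Given the path $\xi$, the process $\Theta$ therefore has independent Gaussian increments. Their means and covariances are integrals of fixed functions of $\xi$ over the corresponding intervals. This description is unchanged when $[l,x]$ is traversed backwards. As $\xi$ is reversible, the two processes
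$$
\big(\xi(l+t),\,\Theta(l+t)-\Theta(l)\big)\quad\text{and}\quad\big(\xi(x-t),\,\Theta(x)-\Theta(x-t)\big),\qquad0\le t\le x-l,
$$
have the same law. Apply to each of them the map
$$
(f,k)\longmapsto\big(f(0),\ k-\tfrac12F(f)+\tfrac12F(f(0))\big).
$$
The first becomes $(\xi(l),\Omega(l+\cdot)-\Omega(l))$, whose components are independent. The second becomes $(\xi(x),\widehat\Omega(x)-\widehat\Omega(x-\cdot))$. Since $l$ and $x$ are arbitrary, the proof is complete.
\end{proof}

\subsection{The coefficients}
Set $(W_0,Z_0)=(W,Z)$ and, for $n\ge1$,
\begin{equation}\label{planarRecursion}
\begin{aligned}
v_n(x)&=\frac{\e^{2W_{n-1}(x)+cx}}{\int_{-\infty}^x\e^{2W_{n-1}(y)+cy}\,\d y}\,,& V_n&=-W_{n-1}+\int_0^xv_n,\\
r_n(x)&=2\int_{-\infty}^x\e^{2V_n(y)-2V_n(x)}\,\d Z_{n-1}(y),& W_n&=V_n+\tfrac12\ln(1+r_n^2),\\
&&Z_n&=Z_{n-1}-\arctan r_n.
\end{aligned}
\end{equation}
Suppose that $W_{n-1},Z_{n-1}$ are independent Brownian motions with drifts $\mu+(n-1)c$ and $\eta$. Apply Proposition \ref{output} to $G=W_{n-1}+cx/2$, for which $V_n=\widehat G+cx/2$. It shows that $v_n(x)\sim\chi^2_{2\mu+(2n-1)c}$, and that $V_n,Z_{n-1}$ are independent Brownian motions with drifts $\mu+nc>0$ and $\eta$. Proposition \ref{planarOutput} then shows that $r_n(x)\sim\mathrm P(\mu+nc,\eta)$, and that $W_n,Z_n$ are again independent Brownian motions with these drifts. So the recursion continues indefinitely.

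Now $v_n(x)$ is independent of the increments of $(V_n,Z_{n-1})$ on $(-\infty,x]$, which determine $r_n(x),v_{n+1}(x),\dots$. Likewise $r_n(x)$ is independent of the increments of $(W_n,Z_n)$ on $(-\infty,x]$, which determine $v_{n+1}(x),r_{n+1}(x),\dots$. This proves Theorem \ref{planarTheorem}(i). The construction commutes with translations, which gives joint stationarity.

By induction, all these processes are continuous semimartingales in the filtration $(\mathscr F_x)$ generated by the increments of $(W,Z)$. The stochastic integrals in (\ref{planarRecursion}) are limits in probability of Riemann sums, so they are unchanged when computed in this larger filtration.

\subsection{The transformation of the equation}
Let $\Im z>0$, let $\C_-$ be the open lower half-plane, and write $\rho=\e^{cx}$. Equation (\ref{planar}) is satisfied by $M=A/B$, where
\begin{equation}\label{linear}
\d A=-z\rho B\,\d x+2B\circ\d Z,\qquad \d B=z\rho A\,\d x-2B\circ\d W.
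\end{equation}
This linear system has global solutions, and
\begin{equation}\label{wronskian}
\d\big[\e^{2W}\Im(\bar AB)\big]=\Im z\;\rho\,\e^{2W}\big(|A|^2+|B|^2\big)\,\d x.
\end{equation}
Since $\Im M=-\Im(\bar AB)/|B|^2$, a solution of (\ref{planar}) started in $\C_-$ remains there at all later points. The same is true in each environment $(W_n,Z_n)$. As $\omega=1/(z\rho)\in\C_-$, the maps
$$
T_n(w)=v_n\omega+r_n-\frac{1+r_n^2}{r_n+w}
$$
send $\C_-$ into $\{\Im w<v_n\Im\omega\}\subset\C_-$.

\begin{proposition}\label{planarStep}
If $M$ is a $\C_-$-valued solution of (\ref{planar}) in the environment $(W_n,Z_n)$, then $T_n(M)$ is a solution in $(W_{n-1},Z_{n-1})$.
\end{proposition}

\begin{proof}
All the differentials in this proof are of Stratonovich type. Write $v,r,V,Z$ for $v_n,r_n,V_n,Z_{n-1}$. Then $T_n(M)=R+N$, with $R=v\omega$ and $N=(rM-1)/(r+M)$. We have
\begin{gather*}
(r+M)^2\,\d N=(1+r^2)\,\d M+(1+M^2)\,\d r,\\
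(r+M)^2(1+N^2)=(1+r^2)(1+M^2).
\end{gather*}
By (\ref{planarRecursion}),
$$
(1+r^2)\,\d W_n=(1+r^2)\,\d V+r\,\d r,\qquad(1+r^2)\,\d Z_n=(1+r^2)\,\d Z-\d r.
$$
Combining these identities with the equation for $M$, we get
$$
(r+M)^2\big[\d N+z\rho(1+N^2)\,\d x\big]=2(1+r^2)(M\,\d V+\d Z)+\big[(r+M)^2-(1+r^2)\big]\d r.
$$
By (\ref{requation}), the right-hand side equals $(r+M)^2(2\,\d Z-2N\,\d V)$. Since $\d V=v\,\d x-\d W_{n-1}$ and $v=z\rho R$, this says that
$$
\d N=-z\rho(1+N^2+2RN)\,\d x+2N\,\d W_{n-1}+2\,\d Z.
$$
Finally, $\d\ln v=2\,\d W_{n-1}+(c-v)\,\d x$ gives $\d R=-z\rho R^2\,\d x+2R\,\d W_{n-1}$. Adding the last two equations completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{planarTheorem}(ii)}
By conjugation we may assume that $\Im z>0$. Fix $x$, choose any real $r_0$, and let $J$ be the matrix (\ref{jacobi}) built from the coefficients at $x$. The entries $J_{2n,2n+1}$ are independent and form a tight family. So $\sum1/J_{n,n+1}=\infty$ almost surely, and $J$ is essentially self-adjoint by Carleman's criterion.

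As $w$ ranges over $\overline{\C}_-\cup\{\infty\}$, the points
$$
\frac{v_1}{r_0+T_1\circ\cdots\circ T_n(w)}
$$
fill the $n$th Weyl disc of $J$. For an essentially self-adjoint Jacobi matrix, these nested discs shrink to the single point $\langle e_1,(\omega+J)^{-1}e_1\rangle$ \cite{Ak}. The choice $w=\infty$ gives the truncations of (\ref{jfraction}). Hence the fraction converges,
\begin{equation}\label{resolvent}
\frac{v_1}{r_0+M(x,z)}=\big\langle e_1,(\omega+J)^{-1}e_1\big\rangle,
\end{equation}
and no point other than $M(x,z)$ lies in all the sets $T_1\circ\cdots\circ T_n(\C_-)$. The same argument applies to the tails of the fraction. So $M(x,z)=T_1\circ\cdots\circ T_n(w_n)$ for some $\mathscr F_x$-measurable $w_n=w_n(x)\in\C_-$. In particular,
\begin{equation}\label{imaginary}
\Im M(x,z)\le v_1(x)\Im\omega.
\end{equation}

Fix $l$, and let $\tilde M$ solve (\ref{planar}) on $[l,\infty)$ with $\tilde M(l)=M(l,z)$. For each $n$, solve the equation in $(W_n,Z_n)$ from the initial value $w_n(l)$. This solution stays in $\C_-$. By Proposition \ref{planarStep} and pathwise uniqueness, its image under $T_1\circ\cdots\circ T_n$ is $\tilde M$. Thus, for each $x\ge l$, $\tilde M(x)$ lies in all the sets $T_1\circ\cdots\circ T_n(\C_-)$ formed at $x$, and equals $M(x,z)$ almost surely. Taking $l=-1,-2,\dots$ gives the required version. \qed

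\section{Matrix models: proof of Theorem \ref{matrixTheorem}}\label{matrixSection}

For the laws in Theorem \ref{matrixTheorem}, the Borel--Cantelli lemma shows that, almost surely, $u_n/n\to\beta$, $v_n/n\to2\beta$ and $r_n\to0$. The entries in the $n$th row of either matrix are therefore $O(1/n)$, and both matrices are Hilbert--Schmidt. Since $e_1$ is cyclic for a Jacobi matrix $J$, the non-zero eigenvalues are simple. They are the numbers $-1/z$, where $z$ runs over the poles of $\langle e_1,(1/z+J)^{-1}e_1\rangle$.

\subsection{The hard edge}
Let $\Gamma$ be a driftless Brownian motion. By Theorem 1 of \cite{RR}, the $1/\Lambda_k$ are the eigenvalues of the compact operator on $L^2(\R_+,\e^{-(\alpha+1)t-2\Gamma(t)/\sqrt\beta}\,\d t)$ with kernel
$$
\int_0^{\min\{s,t\}}\e^{\alpha\tau+2\Gamma(\tau)/\sqrt\beta}\,\d\tau.
$$
The substitution $t=-\beta y$ turns this operator into $\frac12\beta^2K$, where $K$ is the Green operator of \S\ref{algorithmSection} for
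$$
x=0,\qquad a(y)=\e^{-\beta y},\qquad W(y)=\tfrac12\alpha\beta y-\Gamma(-\beta y)/\sqrt\beta.
$$
This is the setting of Theorem \ref{gammaTheorem} with $c=\beta/2$ and $\mu=\alpha\beta/2$. So the $u_n=u_n(0)$ are independent, with the laws $\chi^2_{\beta(\alpha+n)}$.

Put $2\lambda=-z^2$. Computing $U(0,\lambda)$ both from (\ref{green}) and from the continued fraction, we obtain
$$
\lambda\,\big\langle1,(I+\lambda K)^{-1}1\big\rangle_{L^2(m)}=-\frac z{u_1}\,\big\langle e_1,(1/z+J(u,0))^{-1}e_1\big\rangle.
$$
This holds for $\lambda>0$, and hence as an identity between meromorphic functions of $z$. An eigenfunction $\psi$ of $K$ solves a linear second-order equation with $\psi(0)=0$, and $\psi'(0)$ is a multiple of $\int\psi\,\d m$. So $\psi$ is not orthogonal to $1$. The poles of the left-hand side are therefore exactly the points $z=\pm\beta\sqrt{\Lambda_k}$, which proves (i).

\subsection{The bulk}
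Take $c=\beta$, $\mu=1$ and $\eta=0$ in Theorem \ref{planarTheorem}, with $W(0)=0$, and let $r_0$ be an independent Cauchy variable. The coefficients at $x=0$ then have the laws stated in (ii). Let $J$ be the corresponding matrix.

We use the following facts from \cite{VV2} (Theorem 1 and \S2). In the notation of that paper, $u=4x$, $W(x)=x-b_2(4x)/2$, $Z(x)=b_1(4x)/2$ and $\mathcal H=(A,-B)$.
\begin{enumerate}[(a)]
\item The system (\ref{linear}) has a unique solution that is analytic in $z$ and tends to $(1,0)$ as $x\to-\infty$, uniformly near $z=0$. Its components are real entire functions with no common zero. The law of $z\mapsto(A,B)(x,\e^{-\beta x}z)$ does not depend on $x$.
\item At $z=0$ we have $(A,B)=(1,0)$ and
$$
\partial_zB=\e^{-2W(x)}\int_{-\infty}^x\e^{2W(y)+\beta y}\,\d y,\qquad\partial_zA=2\int_{-\infty}^x\partial_zB\,\d Z.
$$
\item With $z=\beta\lambda/2$,
$$
\zeta_\beta(\lambda)=A(0,z)+r_0B(0,z)=\e^{\lambda\zeta_\beta'(0)}\prod_k(1-\lambda/\lambda_k)\,\e^{\lambda/\lambda_k},
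$$
where the $\lambda_k$ are distinct and form a $\mathrm{Sine}_\beta$ process.
\end{enumerate}

\begin{proposition}\label{identification}
Almost surely, $A(0,z)/B(0,z)=M(0,z)$ for all non-real $z$.
\end{proposition}

\begin{proof}
Write $\tilde M=A/B$. For fixed $z$, (a) shows that $\e^{2W}\Im(\bar AB)\to0$ in probability as $x\to-\infty$. By (\ref{wronskian}), $\tilde M(x,\cdot)$ therefore maps the upper half-plane into $\C_-$. By (b), it has a pole at $0$ with residue $\e^{-\beta x}v_1(x)$. The Nevanlinna representation then shows that $\tilde M$ satisfies (\ref{imaginary}) too. So, for $z$ on the positive imaginary axis,
$$
\Re(z\rho M)\ge v_1\qquad\text{and}\qquad\Re(z\rho\tilde M)\ge v_1.
$$

Fix such a $z$. The difference $\Delta=M-\tilde M$ solves
$$
\d\Delta=-z\rho(M+\tilde M)\Delta\,\d x+2\Delta\circ\d W.
$$
Hence, for $x<0$,
$$
|\Delta(0)|\le|\Delta(x)|\exp\Big(-2W(x)-2\int_x^0v_1\Big)=|\Delta(x)|\,\e^{2W(x)+2\beta x}\,\frac{v_1(0)^2}{v_1(x)^2}\,,
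$$
where we have used $\d\ln v_1=2\,\d W+(\beta-v_1)\,\d x$.

By stationarity, $M(x,z)$ has the law of $M(0,\e^{\beta x}z)$, and similarly for $\tilde M$. By (\ref{resolvent}) and (b), both $wM(0,w)$ and $w\tilde M(0,w)$ tend to $v_1(0)$ as $w\to0$. So $\e^{\beta x}\Delta(x)$ is tight as $x\to-\infty$, and the right-hand side above tends to $0$ in probability. Thus $\Delta(0)=0$ almost surely. Taking countably many $z$ and continuing analytically gives the result.
\end{proof}

By Proposition \ref{identification} and (\ref{resolvent}),
$$
\frac{v_1B(0,z)}{A(0,z)+r_0B(0,z)}=\big\langle e_1,(1/z+J)^{-1}e_1\big\rangle.
$$
By (a) and (c), the poles of the left-hand side are exactly the points $\beta\lambda_k/2$. So the non-zero eigenvalues of $-\frac\beta2J$ are the $1/\lambda_k$. Conjugation by $\operatorname{diag}((-1)^n)$ turns $-J(v,r)$ into $J(v,-r)$, which has the law of $J(v,r)$. This proves the spectral assertion in (ii).

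\subsection{The characteristic polynomials}
By the same symmetry, it remains to show that $\det(I+zJ^{(n)})\to\zeta_\beta(\lambda)$, where $z=\beta\lambda/2$. We have
$$
\det(I+zJ^{(n)})=\e^{z\operatorname{tr}J^{(n)}}\,{\det}_2(I+zJ^{(n)}).
$$
The regularised determinant $\det_2$ is continuous in the Hilbert--Schmidt norm \cite[Theorem 9.2]{Si}. So the second factor converges locally uniformly to the infinite product in (c). We need only identify the limit of the trace.

Let $p_n=\rho/v_n$. From (\ref{planarRecursion}) and (\ref{requation}),
\begin{align*}
\d p_n&=\rho\,\d x-2p_n\circ\d W_{n-1}=-\rho\,\d x+2p_n\circ\d V_n,\\
\d r_n&=-2r_n\circ\d V_n+2\,\d Z_{n-1}=2r_n\circ\d W_n-2\,\d Z_n.
\end{align*}
Therefore
$$
\d\big[r_n(p_n+p_{n+1})\big]=2p_n\,\d Z_{n-1}-2p_{n+1}\,\d Z_n.
$$
There is no Stratonovich correction, because $W_n$ and $Z_n$ are independent for each $n$. Set $I_n=2\int_{-\infty}^0p_{n+1}\,\d Z_n$ and integrate over $(-\infty,0]$. The boundary term at $-\infty$ vanishes in probability, since it is $\rho$ times a stationary process. Summing, and evaluating the coefficients at $x=0$, we get
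$$
\operatorname{tr}J^{(n)}=r_0p_1+I_0-I_n-r_np_{n+1}.
$$
For large $n$, $\E I_n^2=2\beta^{-1}\E\,v_{n+1}^{-2}=O(n^{-2})$, so $I_n\to0$ almost surely. Also $r_np_{n+1}\to0$. By (b), $r_0p_1+I_0=\partial_z(A+r_0B)(0,0)$. Hence $z\operatorname{tr}J^{(n)}\to\lambda\zeta_\beta'(0)$, and Theorem \ref{matrixTheorem} is proved. \qed

\begin{remark}
As $\beta\to\infty$ we have $u_n/\beta\to\alpha+n$, $v_n/\beta\to2n-1$, and $r_n\to0$ for $n\ge1$. The hard-edge fraction then becomes the expansion of a ratio of Bessel functions that appears in \cite[\S6.2]{CT}. The fraction (\ref{jfraction}) at $x=0$ becomes Lambert's expansion of $\cot(\lambda/2)$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ak} N. I. Akhiezer, \emph{The Classical Moment Problem}, Oliver \& Boyd, 1965.

\bibitem{ADY} L. Alili, D. Dufresne and M. Yor, Sur l'identit\'e de Bougerol pour les fonctionnelles exponentielles du mouvement brownien avec drift, in \emph{Exponential Functionals and Principal Values Related to Brownian Motion}, Bibl. Rev. Mat. Iberoamericana, 1997.

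\bibitem{BCFY} P. Baldi, E. Casadio Tarabusi, A. Fig\`a-Talamanca and M. Yor, Non-symmetric hitting distributions on the hyperbolic half-plane and subordinated perpetuities, \emph{Rev. Mat. Iberoamericana} 17 (2001).

\bibitem{BeD} R. Bessonov and S. Denisov, A spectral Szeg\H{o} theorem on the real line, \emph{Adv. Math.} 359 (2020).

\bibitem{BD} P. Bougerol and M. Defosseux, Pitman transforms and Brownian motion in the interval viewed as an affine alcove, arXiv:1808.09182.

\bibitem{Ch} R. Chhaibi, Beta-gamma algebra identities and Lie-theoretic exponential functionals of Brownian motion, arXiv:1404.7029.

\bibitem{CT} A. Comtet and Y. Tourigny, Excursions of diffusion processes and continued fractions, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 47 (2011), 850--874. Numbering as in arXiv:0906.4651.

\bibitem{Du} D. Dufresne, The distribution of a perpetuity, with applications to risk theory and pension funding, \emph{Scand. Actuar. J.} (1990).

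\bibitem{DE} I. Dumitriu and A. Edelman, Matrix models for beta ensembles, \emph{J. Math. Phys.} 43 (2002).

\bibitem{EK} J. Eckhardt and A. Kostenko, The classical moment problem and generalized indefinite strings, arXiv:1707.08394.

\bibitem{KO} M. Keane and N. O'Connell, The M/M/1 queue is Bernoulli, \emph{Colloq. Math.} 110 (2008).

\bibitem{KS} R. Killip and B. Simon, Sum rules for Jacobi matrices and their applications to spectral theory, \emph{Ann. of Math.} 158 (2003).

\bibitem{KW} S. Kotani and S. Watanabe, Krein's spectral theory of strings and generalized diffusion processes, in \emph{Functional Analysis in Markov Processes}, Lecture Notes in Math. 923, Springer, 1982.

\bibitem{LV} Y. Li and B. Valk\'o, Operator level limit of the circular Jacobi $\beta$-ensemble, arXiv:2108.11039.

\bibitem{LW} L. Lorentzen and H. Waadeland, \emph{Continued Fractions with Applications}, North-Holland, 1992.

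\bibitem{MY} H. Matsumoto and M. Yor, A relationship between Brownian motions with opposite drifts via certain enlargements of the Brownian filtration, \emph{Osaka J. Math.} 38 (2001).

\bibitem{OY} N. O'Connell and M. Yor, Brownian analogues of Burke's theorem, \emph{Stochastic Process. Appl.} 96 (2001).

\bibitem{RR} J. A. Ram\'{\i}rez and B. Rider, Diffusion at the random matrix hard edge, \emph{Comm. Math. Phys.} 288 (2009).

\bibitem{Si} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., 2005.

\bibitem{To} Y. Tourigny, Continued fraction solution of Krein's inverse problem, arXiv:1101.2989.

\bibitem{VV1} B. Valk\'o and B. Vir\'ag, The $\mathrm{Sine}_\beta$ operator, \emph{Invent. Math.} 209 (2017).

\bibitem{VV2} B. Valk\'o and B. Vir\'ag, The many faces of the stochastic zeta function, \emph{Geom. Funct. Anal.} 32 (2022); arXiv:2009.04670.

\bibitem{VV3} B. Valk\'o and B. Vir\'ag, Palm measures for Dirac operators and the $\mathrm{Sine}_\beta$ process, \emph{Stochastic Process. Appl.} 163 (2023), 106--135.

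\end{thebibliography}

\end{document}
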